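# Time Changes of Lévy Processes with Measurable Time-Dependent Rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be the generator of a Lévy process in $\mathbb R^d$ with characteristic exponent $\psi$. We determine when the martingale problem for $a(t,x)L$ is well posed for every Borel function $a$ bounded away from zero and infinity. Well-posedness from almost every starting point holds if and only if $\operatorname{Im}\psi=o(\operatorname{Re}\psi)$ as $|\psi|\to\infty$. If $\operatorname{Re}\psi$ grows at least like a power, the same condition characterizes well-posedness from every starting point. When the condition fails, uniqueness is lost for a coefficient taking only two values. In particular, for a nondegenerate strictly stable process $Y$, the equation $dX=\sigma(t,X_-)\,dY$ is unique in law for all scalar Borel $\sigma$ bounded between positive constants if and only if $Y$ is symmetric.

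*Keywords:* Lévy process, time change, martingale problem, measurable coefficients, convex integration.

*MSC:* 60G51, 60H10, 60J35, 35Q84.

## 1. Introduction

Let $Y$ be a Lévy process in $\mathbb R^d$, $d\ge1$, with generator $L$ and characteristic exponent $\psi$. We study the time change equation
$$X_t=X_0+Y_{\tau_t},\qquad \tau_t=\int_0^t a(r,X_r)\,dr,\tag{1.1}$$
where the *rate* $a:[0,\infty)\times\mathbb R^d\to\mathbb R$ is only assumed to be Borel and to satisfy
$$0<\lambda\le a\le\Lambda<\infty\tag{1.2}$$
for some constants $\lambda,\Lambda$. In law, (1.1) is the martingale problem for $a(t,x)L$. If $Y$ is strictly $\alpha$-stable and $a=\sigma^\alpha$, it is also equivalent to
$$dX_t=\sigma(t,X_{t-})\,dY_t .\tag{1.3}$$

When $a$ does not depend on $t$, the clock $\tau$ is the inverse of an additive functional, and (1.2) gives well-posedness for every $Y$ [12, Chapter 6]. For stable processes on the line, sharp results for degenerate rates are in [24], [2]. Döring, Gonon, Prömel and Reichmann [11] treat general Markov processes and rates which are locally Lipschitz in $t$. Uniqueness for stable-like equations with coefficients continuous in $x$ is studied in [8].

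Much less is known when $a$ is measurable in both variables. For Brownian motion on the line, well-posedness is classical [23, Exercise 7.3.3]. In higher dimensions, a measurable diffusion matrix can destroy uniqueness [19], and positive results require structure, such as small mean oscillation [16] or a condition of Cordes type [10]. For $L=\Delta$, the Fokker–Planck equation associated with (1.1) has a unique solution in suitable $L^2$ classes [5], [4]. For stable noise, weak solutions with measurable time-dependent coefficients are constructed in [22], [17]. As far as we know, their uniqueness for $\alpha<2$ has remained undecided, even on the line and for symmetric noise.

We settle the question for all Lévy processes. The answer depends only on whether $Y$ is *asymptotically symmetric*, in the sense that
$$\text{for each }\varepsilon>0\text{ there is }C_\varepsilon\text{ such that}\quad |\operatorname{Im}\psi(\xi)|\le\varepsilon\operatorname{Re}\psi(\xi)+C_\varepsilon\quad\text{for all }\xi\in\mathbb R^d .\tag{1.4}$$

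In Section 3 we show that (1.4) implies well-posedness from almost every starting point. The tool is an energy estimate in a negative norm built from $\psi$. For the Laplacian, such estimates go back to [6], and we follow the resolvent form used on the whole space in [5], [4], [3]. The resulting $L^2$ bound is a version of the duality estimate of [21].

Exceptional starting points can occur. In Section 4 we prove that there are none if $\operatorname{Re}\psi$ grows at least like a power. As in Pierre's work on measure initial data [20], we pass to potentials. His comparison of time-shifted solutions is not available for a time-dependent rate, and we use Blumenthal's zero-one law instead.

In Section 5 we prove the converse: if (1.4) fails, uniqueness fails for a rate with two values. This covers every skewed strictly stable process, however small its skewness. The proof is by convex integration, in the Baire category form of [15], [9]. That method was applied to elliptic equations with measurable coefficients in [1], and convex integration was applied to Fokker–Planck equations with singular drift in [18]. The main new ingredient here is an explicit function, in the spirit of Burkholder's special functions [7], which turns any asymmetry of $\psi$ into non-uniqueness.

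## 2. Preliminaries

Throughout, $Y_0=0$, $\mathbb Ee^{i\xi\cdot Y_s}=e^{-s\psi(\xi)}$ and $P_sf(x)=\mathbb Ef(x+Y_s)$. Thus $Le^{i\xi\cdot x}=-\psi(\xi)e^{i\xi\cdot x}$. We write $L^*$ for the generator of $-Y$, whose exponent is $\overline{\psi(\xi)}=\psi(-\xi)$.

The norm of $L^p(\mathbb R^d)$ is $|\cdot|_p$, and $\langle f,g\rangle=\int fg\,dx$. Absolutely continuous measures are identified with their densities. For a finite signed measure $u$ we set $\hat u(\xi)=\int e^{i\xi\cdot x}u(dx)$ and
$$\|u\|_{-1}^2=(2\pi)^{-d}\int\frac{|\hat u(\xi)|^2}{1+\operatorname{Re}\psi(\xi)}\,d\xi\in[0,\infty].$$
In particular $\|u\|_{-1}\le|u|_2$.

If $\Sigma$ is the Gaussian covariance and $\Pi$ the Lévy measure of $Y$, then
$$\psi(\xi+\xi')-\psi(\xi)-\psi(\xi')=\xi\cdot\Sigma\xi'-\int(1-e^{i\xi\cdot y})(1-e^{i\xi'\cdot y})\,\Pi(dy).$$
By the Cauchy–Schwarz inequality, this is at most $2(\operatorname{Re}\psi(\xi)\operatorname{Re}\psi(\xi'))^{1/2}$ in modulus. Since $|\psi(\xi')|\le C(1+|\xi'|^2)$, we get
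$$|\psi(\xi+\xi')-\psi(\xi)|\le C(1+|\xi'|^2)(1+|\psi(\xi)|^{1/2}).\tag{2.1}$$

**Definition 2.1.** A càdlàg process $X$ is a *solution* to (1.1) if
$$f(X_t)-\int_0^ta(r,X_r)Lf(X_r)\,dr$$
is a martingale for every $f\in C_c^\infty(\mathbb R^d)$. The equation is *well posed* for an initial law if a solution with this initial law exists and all such solutions have the same law on the Skorokhod space.

By a cutoff argument, one may use any smooth $f$ which is bounded together with its derivatives. Hence the laws $\mu_t$ of $X_t$ satisfy
$$\hat\mu_t(\xi)=\hat\mu_s(\xi)-\psi(\xi)\int_s^t\widehat{a\mu_r}(\xi)\,dr,\qquad s\le t,\tag{2.2}$$
where $a\mu_r$ stands for $a(r,\cdot)\mu_r$. Mixtures of solutions are solutions, and so are almost all conditional laws of a solution given $X_0$.

The next lemma is standard (see [12], [11]).

**Lemma 2.2.** *(a) Every solution has the form (1.1), where $Y$ is a Lévy process with exponent $\psi$ relative to a filtration $(\mathcal G_s)$, $X_0$ is $\mathcal G_0$-measurable, and each $\tau_t$ is a stopping time. Conversely, every process of this form is a solution.*

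*(b) If $a$ is Lipschitz, a solution exists for every initial law. It is obtained by taking for $\tau$ the inverse of the function $y$ given by*
$$\dot y_s=1/a(y_s,X_0+Y_s),\qquad y_0=0.\tag{2.3}$$

**Proof.** Given a solution, define $\tau$ by the second identity in (1.1), and put $y=\tau^{-1}$ and $Z_s=X_{y_s}$. By optional stopping at the bounded times $y_s$, the process $e^{i\xi\cdot Z_s}+\psi(\xi)\int_0^se^{i\xi\cdot Z_r}dr$ is a martingale in the time-changed filtration. Hence so is $e^{i\xi\cdot Z_s+s\psi(\xi)}$, and we can take $Y=Z-Z_0$. The converse follows by optional stopping at the times $\tau_t$. Part (b) follows from it, since (2.3) has a unique solution, which is adapted. ∎

A change of variables gives, for Borel $g\ge0$,
$$\int_0^ta(r,X_r)g(X_r)\,dr=\int_0^{\tau_t}g(X_0+Y_s)\,ds,\qquad \lambda t\le\tau_t\le\Lambda t.\tag{2.4}$$

**Lemma 2.3.** *Let $a_n$ and $a$ satisfy (1.2) with the same constants, and let $a_n\to a$ almost everywhere. Let $X^n$ be solutions for the rates $a_n$, with a common initial law. Assume that the measures $\pi_n=dt\,\mathbb P(X^n_t\in dx)$ have densities which are uniformly integrable on bounded sets. Then a subsequence converges in law to a solution $X$ for the rate $a$, and along it*
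$$\mathbb E\int_0^Ta_n(t,X^n_t)\,dt\to\mathbb E\int_0^Ta(t,X_t)\,dt,\qquad T>0.$$

**Proof.** The clocks of the $X^n$ are uniformly bi-Lipschitz, so Lemma 2.2 gives tightness. Let $X$ be the limit of a subsequence. On $[0,T]\times\mathbb R^d$, the measures $\pi_n$ converge weakly to $\pi=dt\,\mathbb P(X_t\in dx)$, which is absolutely continuous.

Fix $\varepsilon>0$. By tightness, uniform integrability and the theorems of Egorov and Lusin, there is a continuous $\tilde a$ with values in $[\lambda,\Lambda]$ such that, on $[0,T]\times\mathbb R^d$,
$$\int|a-\tilde a|\,d\pi\le\varepsilon,\qquad\limsup_n\int|a_n-\tilde a|\,d\pi_n\le\varepsilon.$$
With $\tilde a$ in place of $a_n$, the functionals in Definition 2.1 are bounded. They are also almost surely continuous under the law of $X$, at all but countably many times. So we may pass to the limit in the martingale identities, with an error $O(\varepsilon)$. The same argument gives the last assertion. ∎

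## 3. Equation (1.1) with an asymptotically symmetric exponent

The only hypothesis in this section is the following.

**(i)** The exponent $\psi$ satisfies (1.4).

**Theorem 3.1.** *Under hypothesis (i), for every rate $a$, equation (1.1) is well posed from Lebesgue almost every starting point. It is also well posed for every absolutely continuous initial law.*

**Proof of Theorem 3.1.** We begin with the energy estimate.

**Lemma 3.2.** *Let $u_t,q_t$, $s\le t\le T$, be measurable families of signed measures with bounded total variation, such that $\hat u_t=\hat u_s-\psi\int_s^t\hat q_r\,dr$ and $\|u_s\|_{-1}<\infty$. Assume that $u,q\in L^2((s,T)\times\mathbb R^d)$, and that $qu\ge\lambda u^2$ and $|q|\le\Lambda|u|$ almost everywhere. Then*
$$\|u_t\|_{-1}^2+\lambda\int_s^t|u_r|_2^2\,dr\le e^{C(t-s)}\|u_s\|_{-1}^2,$$
*where $C$ depends only on $\psi,\lambda,\Lambda$.*

**Proof of Lemma 3.2.** Put $A=1+\operatorname{Re}\psi$ and $\varepsilon=\lambda/(4\Lambda)$. By (1.4),
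$$|\psi/A-1|\le\varepsilon+(1+C_\varepsilon)A^{-1/2}.$$
For each $\xi$ we have $\partial_t|\hat u_t|^2/A=-2\operatorname{Re}\big((\psi/A)\,\hat q_t\overline{\hat u_t}\big)$, and the right-hand side is integrable in $(t,\xi)$. Parseval's identity and Young's inequality give
$$\frac d{dt}\|u_t\|_{-1}^2\le-2\langle q_t,u_t\rangle+2|q_t|_2\big(\varepsilon|u_t|_2+(1+C_\varepsilon)\|u_t\|_{-1}\big)\le-\lambda|u_t|_2^2+C\|u_t\|_{-1}^2.$$
Gronwall's lemma finishes the proof. ∎

**Claim 1.** *The marginals of every solution satisfy*
$$\lambda\int_s^T|\mu_t|_2^2\,dt\le e^{C(T-s)}\|\mu_s\|_{-1}^2.\tag{3.1}$$

**Proof of Claim 1.** Let $G_\varepsilon$ be the centered Gaussian density with covariance $\varepsilon I$, and set $u=G_\varepsilon*\mu$ and $q=G_\varepsilon*(a\mu)$. These functions are bounded and integrable. Since $\mu_t\ge0$, we have $\lambda u\le q\le\Lambda u$. By (2.2), Lemma 3.2 applies. As $\|u_s\|_{-1}\le\|\mu_s\|_{-1}$, letting $\varepsilon\to0$ gives (3.1). ∎

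**Claim 2.** *If two solutions have the same marginal $\mu_s$, and $\|\mu_s\|_{-1}<\infty$, then they have the same law on $[s,\infty)$.*

**Proof of Claim 2.** Suppose that $X^1,X^2$ have the same joint law at times $s=t_1<\dots<t_k$. For a Borel function $0\le F\le1$ and $t\ge t_k$, put
$$\nu^j_t=\mathbb E\big[F(X^j_{t_1},\dots,X^j_{t_k});\,X^j_t\in\cdot\,\big],\qquad j=1,2.$$
These measures satisfy (2.2). They are dominated by the marginals of $X^j$, so by Claim 1 they belong to $L^2((t_k,T)\times\mathbb R^d)$. Lemma 3.2, with $u=\nu^1-\nu^2$ and $q=au$, gives $\nu^1=\nu^2$. The claim follows by induction on $k$. ∎

**Proof of Theorem 3.1 (continued).** Take an initial density in $L^2$. Let $a_n$ be space-time mollifications of $a$, and let $X^n$ be the solutions given by Lemma 2.2(b). By (3.1), Lemma 2.3 applies, so a solution exists. It is unique in law by Claim 2. Choosing a strictly positive initial density and conditioning on $X_0$, we obtain a solution from almost every point.

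Consider the triples $(x,\mathbb P,\mathbb P')$ such that $\mathbb P\ne\mathbb P'$ are laws of solutions starting from $x$. They form a Borel set, because the martingale property can be tested by countably many identities. Its projection $E$ on $\mathbb R^d$ is analytic. By the Jankov–von Neumann theorem [14, Theorem 18.1], there is a Lebesgue measurable selection $x\mapsto(\mathbb P_x,\mathbb P'_x)$ on $E$.

Suppose that $E$ has positive measure. Countably many bounded continuous functionals separate laws. So, for one such functional $F$, the difference $\mathbb E_xF-\mathbb E'_xF$ has a fixed strict sign on a set $E'\subset E$ of finite positive measure. Averaging over $E'$ produces two different solutions with the same initial density in $L^2$, a contradiction.

The assertion about absolutely continuous initial laws now follows by mixing and conditioning. ∎

Uniqueness in law also determines the clock.

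**Corollary 3.3.** *Suppose that (1.1) is well posed from $x$, and let $Y$ be a Lévy process relative to a filtration $(\mathcal G_s)$. Then any two families $\tau,\tau'$ of stopping times solving $\tau_t=\int_0^ta(r,x+Y_{\tau_r})\,dr$ are indistinguishable.*

**Proof.** The maximum $\tau\vee\tau'$ solves the same equation. By Lemma 2.2(a) and uniqueness in law, $\mathbb E\tau_t=\mathbb E\tau'_t=\mathbb E(\tau_t\vee\tau'_t)$ for every $t$. ∎

**Remark 3.4.** The word "almost" cannot be removed from Theorem 3.1. Let $S^k$ be independent continuous-time simple random walks of rate one, and consider the symmetric Lévy process $Y_s=\sum_{k\ge1}S^k_s/(k!)^2$. For fixed $s$, almost surely $|S^k_s|\le\sqrt k$ for large $k$, and then
$$(k+1)^2\operatorname{dist}\big((k!)^2Y_s,\mathbb Z\big)=|S^{k+1}_s|+O(1/k).$$
By the law of large numbers, the Borel function
$$F(x)=\limsup_n\frac1n\sum_{k\le n}(k+1)^4\operatorname{dist}\big((k!)^2x,\mathbb Z\big)^2$$
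satisfies $F(Y_s)=s$ almost surely. Put $a(t,x)=2$ if $F(x)=2t$, and $a(t,x)=1$ otherwise. Then both $Y_t$ and $Y_{2t}$ are solutions starting from $0$.

## 4. Equation (1.1) for arbitrary initial laws

We now add a growth condition.

**(ii)** There are $c,\gamma_0>0$ such that $\operatorname{Re}\psi(\xi)\ge c|\xi|^{\gamma_0}$ for all sufficiently large $|\xi|$.

Under (ii), $Y_s$ has a continuous density $p_s$ for $s>0$, and
$$p_s\le\vartheta(s):=(2\pi)^{-d}\int e^{-s\operatorname{Re}\psi}\,d\xi,\qquad\vartheta(s)\le Cs^{-d/\gamma_0}\ \text{ for }s\le1.\tag{4.1}$$
The function $\vartheta$ is decreasing.

**Theorem 4.1.** *Under hypotheses (i) and (ii), equation (1.1) is well posed for every rate and every initial law.*

The theorem applies to every nondegenerate symmetric stable process, whatever its spectral measure. It also applies to every Lévy process with a nondegenerate Gaussian part, because $\operatorname{Im}\psi(\xi)=o(|\xi|^2)$ always holds.

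**Proof of Theorem 4.1.** We need two consequences of (ii).

**Lemma 4.2.** *Every solution satisfies $\|\mu_t\|_{-1}^2\le Ce^{\Lambda t}\vartheta(\lambda t)$ for $t>0$, where $C$ depends only on $\psi$.*

**Proof.** Let $g=G_\varepsilon*\mu_t$ and $\mathcal Rg=\int_0^\infty e^{-s}P_sg\,ds$. By Lemma 2.2(a) and the strong Markov property of $Y$,
$$e^{-\Lambda t}\,\mathbb E\,\mathcal Rg(X_t)\le\mathbb E\int_{\tau_t}^\infty e^{-s}g(X_0+Y_s)\,ds\le\int_{\lambda t}^\infty e^{-s}\vartheta(s)\,ds\le\vartheta(\lambda t).$$
On the other hand,
$$\mathbb E\,\mathcal Rg(X_t)=(2\pi)^{-d}\int\hat G_\varepsilon\,|\hat\mu_t|^2\operatorname{Re}\frac1{1+\psi}\,d\xi.$$
By (i), $\operatorname{Re}(1+\psi)^{-1}\ge C^{-1}(1+\operatorname{Re}\psi)^{-1}$. Now let $\varepsilon\to0$. ∎

**Lemma 4.3.** *For every $M>1$, $\ \limsup_{s\to0}\int p_s\wedge p_{Ms}\,dx>0$.*

**Proof.** We use Parseval's identity, (1.4), and the inequalities $1-\cos x\le|x|$ and $xe^{-x}\le1$. They give
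$$\begin{aligned}\vartheta(s)\int p_s\wedge p_{Ms}\,dx\ge\langle p_s,p_{Ms}\rangle&=(2\pi)^{-d}\int e^{-(M+1)s\operatorname{Re}\psi}\cos\big((M-1)s\operatorname{Im}\psi\big)\,d\xi\\&\ge\vartheta((M+1)s)-(\varepsilon+MsC_\varepsilon)\,\vartheta(s).\end{aligned}$$
Moreover $\limsup_{s\to0}\vartheta((M+1)s)/\vartheta(s)>0$, since otherwise $\vartheta$ would grow faster than every power of $1/s$, contrary to (4.1). It remains to choose $\varepsilon$ smaller than this limit superior. ∎

**Proof of Theorem 4.1 (continued).** By Lemma 4.2 and (3.1), the marginals of any solution are bounded in $L^2((\varepsilon,T)\times\mathbb R^d)$, uniformly over the rates satisfying (1.2). Their mass on $(0,\varepsilon)\times\mathbb R^d$ is $\varepsilon$. So Lemma 2.3 applies to mollified rates and gives existence.

For uniqueness, conditioning and translation reduce the problem to two solutions $X^1,X^2$ starting from $0$. By Lemma 4.2, Claim 2 of Section 3 and right continuity, it suffices to show that their marginals agree at each time $T>0$. Put
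$$v_t=\mu^1_t-\mu^2_t,\qquad V_t=\int_0^tav_r\,dr.$$
Then $\hat v_t=-\psi\hat V_t$, so it is enough to prove that $V_T=0$. By (2.4), both measures $\int_0^ta\mu^j_r\,dr$ lie between $\int_0^{\lambda t}p_s\,ds$ and $\int_0^{\Lambda t}p_s\,ds$. Hence
$$|V_t|\le\int_{\lambda t}^{\Lambda t}p_s\,ds.\tag{4.2}$$

Fix a probability density $g\in C_c^\infty(\mathbb R^d)$. Theorem 3.1, applied to $-Y$ and the rate $a((T-t)^+,x)$, gives a solution $X^*$ with initial density $g$. Let $n_t$ be the law of $X^*_{T-t}$, and set $U_t=\int_0^tan_r\,dr$ for $0\le t\le T$. By (3.1), (2.2) and (2.4),
$$n\in L^2((0,T)\times\mathbb R^d),\qquad\hat n_t-\hat n_s=\bar\psi\,(\hat U_t-\hat U_s),\qquad0\le U_t\le K:=\Lambda T|g|_\infty.\tag{4.3}$$

For each $\xi$ we have
$$\partial_t\big(\hat V_t\overline{\hat n_t}\big)=\widehat{av_t}\,\overline{\hat n_t}-\hat v_t\,\overline{\widehat{an_t}}.$$
For $t>0$, the right-hand side is integrable over $(t,T)\times\mathbb R^d$, and its integral vanishes by Parseval's identity. Therefore
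$$\langle V_T,g\rangle=\langle V_t,n_t\rangle\quad\text{for almost every }t\in(0,T).\tag{4.4}$$

For $b>1/\lambda$ and $0<s\le T/b$, define
$$N^b_s=U_{bs}-U_{s/\Lambda}.$$

**Claim 1.** *As $s\to0$, $N^b_s(Y_s)$ converges in $L^1(\Omega)$ to a constant $c_*$ which does not depend on $b$.*

**Proof of Claim 1.** By (4.3), $\partial_s\hat N^b_s-\bar\psi\hat N^b_s=\hat F_s$, where
$$F_s=\big(b\,a(bs,\cdot)-1\big)n_{bs}+\big(1-\Lambda^{-1}a(s/\Lambda,\cdot)\big)n_{s/\Lambda}\ge(b\lambda-1)\,n_{bs}\ge0.$$
The multiplier of $P_s$ is $e^{-s\bar\psi}$. Hence, for $0<r<s$,
$$P_{s-r}N^b_s-N^b_r=\int_r^sP_{s'-r}F_{s'}\,ds'\quad\text{almost everywhere.}$$
Since $Y_r$ has a density, $N^b_s(Y_s)$ is a submartingale with values in $[0,K]$. Taking expectations and letting $r\to0$, we also find
$$(b\lambda-1)\int_0^{T/b}\langle n_{bs},p_s\rangle\,ds\le K.\tag{4.5}$$
By the convergence theorem for reversed submartingales, $N^b_s(Y_s)$ has a limit in $L^1(\Omega)$ as $s\to0$. By Blumenthal's zero-one law, the limit is a constant $c_b$.

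If $1/\lambda<b_0<b_1$, then $0\le N^{b_1}_s-N^{b_0}_s\le\Lambda s\int_{b_0}^{b_1}n_{bs}\,db$. So (4.5) gives
$$\int_0^{T/b_1}\mathbb E\big[(N^{b_1}_s-N^{b_0}_s)(Y_s)\big]\,\frac{ds}s<\infty.$$
This forces $c_{b_1}=c_{b_0}$. ∎

**Claim 2.** *We have $c_*=0$.*

**Proof of Claim 2.** Take $b=2/\lambda$ and $M=b\Lambda$. Then $N^b_{Ms}=N^{bM}_s-N^b_s$. By Claim 1, $N^b_{Ms}(Y_s)\to0$ and $N^b_{Ms}(Y_{Ms})\to c_*$ in $L^1(\Omega)$. Consequently
$$c_*\int p_s\wedge p_{Ms}\,dx\le\mathbb E\,N^b_{Ms}(Y_s)+\mathbb E\big|N^b_{Ms}(Y_{Ms})-c_*\big|\to0,$$
and Lemma 4.3 applies. ∎

Finally, we integrate (4.4) over $t\in(0,\varepsilon)$ and use (4.2). By Claims 1 and 2,
$$\varepsilon\,|\langle V_T,g\rangle|\le\int_0^{\Lambda\varepsilon}\!\!\int_{s/\Lambda}^{s/\lambda}\langle p_s,n_t\rangle\,dt\,ds\le\frac1\lambda\int_0^{\Lambda\varepsilon}\mathbb E\,N^b_s(Y_s)\,ds=o(\varepsilon).$$
Thus $\langle V_T,g\rangle=0$. Since $g$ was arbitrary, $V_T=0$. ∎

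## 5. The loss of uniqueness

In this section we make the opposite assumption to (i).

**(j)** The exponent $\psi$ does not satisfy (1.4).

**Theorem 5.1.** *Assume (j).*

*(a) There is a rate with two values, periodic in all variables, for which (1.1) has two solutions with different laws from each starting point in a set of positive Lebesgue measure.*

*(b) If (ii) also holds, there is a rate with two values for which (1.1) has two solutions with different laws for every initial law.*

**Proof of Theorem 5.1.** By (j), there are $\varepsilon>0$ and points $\xi_n$ with $|\operatorname{Im}\psi(\xi_n)|>\varepsilon\operatorname{Re}\psi(\xi_n)+n$. After changing signs and passing to a subsequence,
$$|\xi_n|\to\infty,\qquad|\psi(\xi_n)|\to\infty,\qquad\frac{\psi(\xi_n)}{|\psi(\xi_n)|}\to e^{i\theta},\quad0<\theta\le\frac\pi2.\tag{5.1}$$
By (2.1), these properties survive rounding, so we may assume $\xi_n\in\mathbb Z^d$. Put $\zeta=-ie^{i\theta}$ and $\rho=\operatorname{Re}\zeta=\sin\theta>0$.

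We shall construct two positive solutions of the linear equation $\partial_tu=L^*q$ with the same ratio $q/u$. This ratio will be the rate. Points of $\mathbb R^4$ are written $z=(u_1,q_1,u_2,q_2)$. A *wave vector* is a vector of the form
$$v=(c_1,\,r\zeta c_1,\,c_2,\,r\zeta c_2)\in\mathbb C^4,\qquad c_1,c_2\in\mathbb C,\quad r>0.$$
For a real function $F$ of class $C^2$, we set
$$\mathcal Q_F(z;v)=D^2F(z)[\operatorname{Re}v,\operatorname{Re}v]+D^2F(z)[\operatorname{Im}v,\operatorname{Im}v].$$

**Lemma 5.2.** *There are $p\in(1,2)$, $R>0$, an open set $\mathcal U\subset(0,\infty)^4$ and a smooth function $\Phi$ on $\mathcal U$ with the following properties.*

1. *On $\mathcal U$ we have $e^{-R}\le q_j/u_j\le e^R$ and $\Phi\ge u_1^p+u_2^p$. The set $\mathcal U$ contains a point $\bar z=(1,\bar a_1,1,\bar a_2)$ with $\bar a_1\ne\bar a_2$.*
2. *If $z_n\in\mathcal U$, $z_n\to z\notin\mathcal U$ and $\liminf\Phi(z_n)<\infty$, then $u_1,u_2>0$ at $z$, and $q_1/u_1=q_2/u_2\in\{e^{-R},e^R\}$.*
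3. *For each $z\in\mathcal U$ there is a wave vector $v$ with $\mathcal Q_\Phi(z;v)<0$.*

**Proof.** We use the coordinates
$$\ell_j=\log(q_j/u_j),\qquad m=\tfrac12(\ell_1+\ell_2),\qquad\delta=\tfrac12(\ell_1-\ell_2).$$
Given a wave vector $v$, put $s_j=\ell_j-\log r$ and $f_j=c_j/u_j$. The derivative of $\ell_j$ in the direction $v$ is
$$w_j=f_j\,(e^{-s_j}\zeta-1).\tag{5.2}$$
If $s_j\neq0$, then
$$\mathcal Q_{\ell_j}=|f_j|^2(1-e^{-2s_j})=b(s_j)\,|w_j|^2,\qquad\text{where } b(s)=\frac{\sinh s}{\cosh s-\rho}.\tag{5.3}$$
The function $b$ is odd, and
$$b'(s)=\frac{1-\rho\cosh s}{(\cosh s-\rho)^2}.$$
Because $\rho>0$, there is $s_0>0$ with $b'(s_0)<0$. This is where the asymmetry enters.

Let $\beta(\delta)=\frac12\big(b(s_0+\delta)-b(s_0-\delta)\big)$. Choose $k\in(0,1]$ and $0<\eta\le\frac12\min(1,s_0)$ such that
$$\beta(\delta)/\delta\le-2k^2\quad\text{for }0<|\delta|\le\eta.\tag{5.4}$$
Define $R=\pi/(2k)$ and
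$$\mathcal U=\big\{z\in(0,\infty)^4:\ |m|<R,\ |\delta|<\eta\cos km\big\},\qquad h=\frac{\delta}{\cos km}.$$
Since $\cos km\le k(R-|m|)$, we have $|\ell_j|<R$ on $\mathcal U$. We take $\bar a_1=e^{\eta/2}$ and $\bar a_2=e^{-\eta/2}$.

Put $C_0=(1-e^{-s_0/2})^{-1}$, $\kappa=4C_0+2$ and $B(\ell)=1+e^{\kappa R}-e^{\kappa\ell}$. Choose $p\in(1,2)$ so close to $1$ that
$$p(p-1)\,C_0^2\,(1+e^{\kappa R})<\kappa e^{-\kappa R}.\tag{5.5}$$
The function we need is
$$\Phi=\frac1{\eta^2-h^2}+\sum_{j=1}^2\big(u_j^p+u_j^{1-p}\big)B(\ell_j).$$
Property 1 holds because $B(\ell_j)\ge1$ on $\mathcal U$.

In property 2, along a subsequence the $u_j$ stay away from zero and $|h|\le\eta'$ for some $\eta'<\eta$. So the limit satisfies $|m|\le R$ and $|\delta|\le\eta'\cos km$. As it lies outside $\mathcal U$, we must have $|m|=R$ and $\delta=0$.

To prove property 3, fix $z\in\mathcal U$ and put
$$\omega=-kh\sin km,\qquad w=(w_1,w_2)=(1+\omega,\,1-\omega).$$
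Note that $|\omega|\le\frac12$. Take $r=e^{m\mp s_0}$, so that $s_1=\delta\pm s_0$ and $s_2=-\delta\pm s_0$. Then $|s_j|\ge s_0/2$, so $|e^{-s_j}\zeta-1|\ge1/C_0$. For each sign, we can therefore solve (5.2) for $c_1,c_2$. This gives two wave vectors $v^\pm$ with the same real $w$, and with $|f_j|\le C_0|w_j|$.

Regard $h$ as a function of $(\ell_1,\ell_2)$. Direct differentiation gives
$$Dh\cdot w=0,\qquad D^2h[w,w]=k^2h,\qquad w_1^2\,\partial_1h-w_2^2\,\partial_2h=\frac{1-\omega^2}{\cos km}.$$
The mean of $b(s_j)$ over the two signs is $\beta(\delta)$ for $j=1$, and $-\beta(\delta)$ for $j=2$. By (5.3) and the chain rule,
$$\frac12\sum_\pm\mathcal Q_h(z;v^\pm)=k^2h+\beta(\delta)\,\frac{1-\omega^2}{\cos km}.$$
This vanishes if $\delta=0$. Otherwise it equals $h\big(k^2+(1-\omega^2)\beta(\delta)/\delta\big)$, which by (5.4) has the sign opposite to that of $h$. Since $Dh\cdot w=0$, the function $H=(\eta^2-h^2)^{-1}$ satisfies
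$$\sum_\pm\mathcal Q_H(z;v^\pm)=2hH^2\sum_\pm\mathcal Q_h(z;v^\pm)\le0.\tag{5.6}$$

Next let $F=u_j^\gamma B(\ell_j)$ with $\gamma\in\{p,1-p\}$. In both cases $\gamma(\gamma-1)=p(p-1)$ and $|\gamma-1|\le2$. For $v=v^\pm$,
$$\begin{aligned}u_j^{-\gamma}\mathcal Q_F&=\gamma(\gamma-1)B|f_j|^2+2(\gamma-1)B'\operatorname{Re}(f_j\bar w_j)+(B''-B')|w_j|^2\\&\le|w_j|^2\Big(p(p-1)C_0^2(1+e^{\kappa R})+\kappa e^{\kappa\ell_j}(4C_0+1-\kappa)\Big).\end{aligned}$$
This is negative by (5.5) and the choice of $\kappa$. Together with (5.6), it gives $\sum_\pm\mathcal Q_\Phi(z;v^\pm)<0$. So one of $v^+,v^-$ has the required property. ∎

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $Q=\mathbb T\times\mathbb T^d$. All tori carry normalized Lebesgue measure, and functions on them are identified with periodic functions. Let $\mathcal X$ be the set of smooth maps $\mathbf z=(u_1,q_1,u_2,q_2):Q\to\mathcal U$ such that
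$$u_j=1+L^*\varphi_j,\qquad q_j=\bar a_j+\partial_t\varphi_j,\qquad\int_Q\Phi(\mathbf z)<\Phi(\bar z)+1,\tag{5.7}$$
for some $\varphi_1,\varphi_2\in C^\infty(Q)$ vanishing for $t$ near $0$. The set $\mathcal X$ contains the constant $\bar z$. By property 1, it is bounded in $L^p(Q;\mathbb R^4)$.

**Lemma 5.3.** *Every $z\in\mathcal U$ has an open neighborhood $O$ and a constant $c>0$ with the following property. Each $\mathbf z\in\mathcal X$ is the weak limit in $L^p$ of a sequence $\mathbf z_n\in\mathcal X$ such that*
$$\liminf_n\int_Q|\mathbf z_n-\mathbf z|\ge c\,\big|\{\mathbf z\in O\}\big|.$$

**Proof.** Take a wave vector $v$, with parameters $c_1,c_2,r$, such that $\mathcal Q_\Phi(z;v)<0$. Replace it by a small multiple and take for $O$ a small ball around $z$. Then the points $z'+s\operatorname{Re}(ve^{i\Theta})$, with $z'\in O$, $s\in[0,1]$ and $\Theta\in\mathbb T$, stay in a compact subset of $\mathcal U$. By Taylor's formula, we may also arrange that
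$$\int_{\mathbb T}\Phi\big(z'+s\operatorname{Re}(ve^{i\Theta})\big)\,d\Theta\le\Phi(z').\tag{5.8}$$

Given $\mathbf z\in\mathcal X$, choose a smooth $\chi:Q\to[0,1]$ supported in $\{\mathbf z\in O\}\cap\{t\ne0\}$, with $\int_Q\chi\ge\frac12|\{\mathbf z\in O\}|$. For $0<t<2\pi$ put $\Theta_n=\xi_n\cdot x+r|\psi(\xi_n)|t$. Define $\mathbf z_n$ by the first two identities in (5.7), with $\varphi_j$ replaced by
$$\varphi_j-\operatorname{Re}\Big(c_j\,\chi\,e^{i\Theta_n}\big/\,\overline{\psi(\xi_n)}\Big).$$
Expanding $\chi$ in a Fourier series in $x$ and using (2.1), we obtain
$$L^*(\chi e^{i\Theta_n})=-\overline{\psi(\xi_n)}\,\chi e^{i\Theta_n}+O\big(|\psi(\xi_n)|^{1/2}\big)$$
uniformly on $Q$. By (5.1), $-ir|\psi(\xi_n)|/\overline{\psi(\xi_n)}\to r\zeta$. Therefore
$$\mathbf z_n=\mathbf z+\chi\operatorname{Re}(ve^{i\Theta_n})+o(1)\quad\text{uniformly on }Q.$$
In particular, $\mathbf z_n$ takes its values in a fixed compact subset of $\mathcal U$ for large $n$.

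Since $|\xi_n|\to\infty$, the Riemann–Lebesgue lemma gives $\int_QF(t,x,\Theta_n)\to\int_Q\int_{\mathbb T}F(t,x,\Theta)\,d\Theta$ for every continuous $F$ on $Q\times\mathbb T$. Hence $\mathbf z_n\to\mathbf z$ weakly. By (5.8), $\lim\int_Q\Phi(\mathbf z_n)\le\int_Q\Phi(\mathbf z)$, so $\mathbf z_n\in\mathcal X$ for large $n$. Finally,
$$\int_Q|\mathbf z_n-\mathbf z|\to\int_Q\chi\cdot\int_{\mathbb T}|\operatorname{Re}(ve^{i\Theta})|\,d\Theta,$$
and the last factor is positive. ∎

The next lemma identifies the elements of $\mathcal X$ with marginals of solutions.

**Lemma 5.4.** *Let $\mathbf z\in\mathcal X$ and $j\in\{1,2\}$. Let $X$ be the solution given by Lemma 2.2(b) for the smooth rate $q_j/u_j$, with $X_0$ uniform on $[0,2\pi)^d$. Then $X_t$, reduced modulo $2\pi$, has density $u_j(t,\cdot)$ on $\mathbb T^d$.*

**Proof.** We drop the index $j$ and write $a=q/u$ and $\phi=\bar at+\varphi$. By (5.7),
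$$-a^{-1}\partial_t\phi+L^*\phi=-1,\qquad\phi(0,\cdot)=0.\tag{5.9}$$
Consider $Z=X_0+Y$ and $Z^*=X_0-Y$ as processes on $\mathbb T^d$. Fix $t>0$, and let $S$ be the time at which the solution of
$$\dot y^*_r=-1/a(y^*_r,Z^*_r),\qquad y^*_0=t,$$
reaches zero. The time $S$ is bounded, so (5.9) and Dynkin's formula give $\mathbb E[S\,|\,Z^*_0=x]=\phi(t,x)$.

Let $y$ solve (2.3), and fix $s>0$. Solutions of this differential equation do not cross. So $y_s<t$ if and only if the solution taking the value $t$ at time $s$ is positive at time $0$. Since $Z_0$ is uniform, the time reversal of $Z$ on $[0,s]$ has the law of $Z^*$. It follows that, for $g\in C(\mathbb T^d)$,
$$\mathbb E[g(Z_s);\,y_s<t]=\mathbb E[g(Z^*_0);\,S>s].$$
Integrating in $s$ and using (2.4), we get
$$\mathbb E\int_0^ta(r,X_r)g(X_r)\,dr=\int_{\mathbb T^d}g\,\phi(t,\cdot).$$
Taking the right derivative in $t$ gives $\mathbb E[a(t,X_t)g(X_t)]=\int_{\mathbb T^d}g\,q(t,\cdot)$. Now replace $g$ by $g/a(t,\cdot)$. ∎

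**Proof of Theorem 5.1 (continued).** The weak closure $\mathcal K$ of $\mathcal X$ in $L^p$ is compact and metrizable. The $L^p$ norm is lower semicontinuous on $\mathcal K$, so by Baire's theorem it has a point of continuity $\mathbf z$. By uniform convexity of $L^p$, every sequence in $\mathcal K$ converging weakly to $\mathbf z$ converges strongly. Fix $\mathbf z_n\in\mathcal X$ converging to $\mathbf z$ in $L^p$ and almost everywhere.

We claim that $\mathbf z\notin\mathcal U$ almost everywhere. Countably many of the neighborhoods of Lemma 5.3 cover $\mathcal U$. If the claim were false, one of them would satisfy $|\{\mathbf z\in O\}|>0$, and hence $\liminf|\{\mathbf z_n\in O\}|>0$. Applying Lemma 5.3 to each $\mathbf z_n$, we would find $\mathbf z'_n\in\mathcal X$ converging weakly to $\mathbf z$, with $\liminf\int_Q|\mathbf z'_n-\mathbf z_n|>0$. This is impossible, since both sequences converge strongly to $\mathbf z$.

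By (5.7) and Fatou's lemma, $\liminf\Phi(\mathbf z_n)<\infty$ almost everywhere. Property 2 of Lemma 5.2 now gives a Borel function $a:Q\to\{e^{-R},e^R\}$ such that
$$a_{j,n}:=q_{j,n}/u_{j,n}\to a\quad\text{almost everywhere, for both }j=1,2.$$

Let $X^{j,n}$ be the solution of Lemma 5.4 for the rate $a_{j,n}$. The law of $X^{j,n}_t$ on $\mathbb R^d$ is dominated by $u_{j,n}(t,x)\,dx$, and the functions $u_{j,n}$ are bounded in $L^p(Q)$. Moreover,
$$\mathbb E\int_0^{2\pi}a_{j,n}(t,X^{j,n}_t)\,dt=2\pi\int_Qq_{j,n}=2\pi\bar a_j.$$
Lemma 2.3 yields solutions $X^1,X^2$ for the same rate $a$, both with uniform initial law on $[0,2\pi)^d$, such that
$$\mathbb E\int_0^{2\pi}a(t,X^j_t)\,dt=2\pi\bar a_j.$$
Since $\bar a_1\ne\bar a_2$, their laws differ.

Conditioning on $X_0$ and using periodicity, we obtain measurable families $\mathbb P^1_x,\mathbb P^2_x$ of laws of solutions, defined for almost every $x\in\mathbb R^d$. They differ for all $x$ in a periodic set $E$ of positive measure. This proves (a).

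Now assume (ii). Since $Y_1$ has a density, $\operatorname{Re}\psi(\xi)>0$ for $\xi\ne0$. Hence $\sum_{\xi\in\mathbb Z^d\setminus\{0\}}e^{-s\operatorname{Re}\psi(\xi)}\le\frac12$ for some large $s$. For any initial law, $X_0+Y_s$ is absolutely continuous, and its reduction modulo $2\pi$ has density at least $\frac12$. So it belongs to $E$ with positive probability.

Put $t_0=se^R$. Consider the rate equal to $e^{-R}$ for $t<t_0$ and to $a(t-t_0,x)$ for $t\ge t_0$. Run $X_t=X_0+Y_{e^{-R}t}$ up to time $t_0$, and continue with $\mathbb P^1_{X_{t_0}}$ or with $\mathbb P^2_{X_{t_0}}$. This gives two solutions with different laws, and proves (b). ∎

Theorems 3.1, 4.1 and 5.1 combine into the following characterization.

**Corollary 5.5.** *For any Lévy process in $\mathbb R^d$, equation (1.1) is well posed from almost every starting point for every rate if and only if (1.4) holds. Under (ii), the same is true with "every" in place of "almost every".*

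**Corollary 5.6.** *Let $Y$ be strictly $\alpha$-stable in $\mathbb R^d$, $0<\alpha\le2$, with $\operatorname{Re}\psi(\xi)>0$ for $\xi\ne0$.*

*(a) If $Y$ is symmetric, then for every Borel $\sigma$ bounded between two positive constants and every initial law, (1.3) has a weak solution, which is unique in law.*

*(b) If $Y$ is not symmetric, there is a Borel $\sigma$ with two positive values such that, for every initial law, (1.3) has two weak solutions with different laws.*

**Proof.** Strict stability means that $\psi(r\xi)=r^\alpha\psi(\xi)$ for $r>0$. So (ii) holds, and (1.4) is equivalent to $\operatorname{Im}\psi\equiv0$, that is, to symmetry.

By Itô's formula, a weak solution of (1.3) solves (1.1) with $a=\sigma^\alpha$. Conversely, a solution $X$ of (1.1) is a semimartingale, and $\int_0^\cdot\sigma(t,X_{t-})^{-1}dX_t$ has the characteristics of $Y$. Hence this integral is a copy of $Y$ (see [13, Chapter II]), and $X$ solves (1.3). Now apply Theorems 4.1 and 5.1(b). ∎

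**Remark 5.7.** The proof of Theorem 3.1 uses (1.4) only for $\varepsilon=\lambda/(4\Lambda)$. So the ratio $\Lambda/\lambda$ in Theorem 5.1(a) must be large when the asymmetry of $\psi$ is small. We have not determined the smallest ratio for which uniqueness fails.

## References

[1] K. Astala, D. Faraco, L. Székelyhidi Jr., Convex integration and the $L^p$ theory of elliptic equations, *Ann. Sc. Norm. Super. Pisa Cl. Sci.* 7 (2008).

[2] S. Baguley, L. Döring, A. Kyprianou, General path integrals and stable SDEs, *J. Eur. Math. Soc.* 26 (2024).

[3] V. Barbu, M. Röckner, F. Russo, Stochastic porous media equations in $\mathbb R^d$, *J. Math. Pures Appl.* 103 (2015).

[4] N. Belaribi, F. Russo, Uniqueness for Fokker–Planck equations with measurable coefficients and applications to the fast diffusion equation, *Electron. J. Probab.* 17 (2012).

[5] Ph. Blanchard, M. Röckner, F. Russo, Probabilistic representation for solutions of an irregular porous media type equation, *Ann. Probab.* 38 (2010).

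[6] H. Brezis, M. G. Crandall, Uniqueness of solutions of the initial-value problem for $u_t-\Delta\varphi(u)=0$, *J. Math. Pures Appl.* 58 (1979).

[7] D. L. Burkholder, Boundary value problems and sharp inequalities for martingale transforms, *Ann. Probab.* 12 (1984).

[8] Z.-Q. Chen, X. Zhang, Uniqueness of stable-like processes, arXiv:1604.02681.

[9] C. De Lellis, L. Székelyhidi Jr., The Euler equations as a differential inclusion, *Ann. of Math.* 170 (2009).

[10] N. G. Dokuchaev, Cordes conditions and some alternatives for parabolic equations and discontinuous diffusion, *Differential Equations* 33 (1997).

[11] L. Döring, L. Gonon, D. J. Prömel, O. Reichmann, Existence and uniqueness results for time-inhomogeneous time-change equations and Fokker–Planck equations, arXiv:1812.08579.

[12] S. N. Ethier, T. G. Kurtz, *Markov Processes: Characterization and Convergence*, Wiley, 1986.

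[13] J. Jacod, A. N. Shiryaev, *Limit Theorems for Stochastic Processes*, 2nd ed., Springer, 2003.

[14] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[15] B. Kirchheim, *Rigidity and Geometry of Microstructures*, Lecture Notes 16, MPI Leipzig, 2003.

[16] N. V. Krylov, Once again about weak uniqueness for SDE with singular coefficients, arXiv:2410.19137.

[17] V. P. Kurenok, On solutions of equations with measurable coefficients driven by $\alpha$-stable processes, arXiv:1808.08182.

[18] H. Lü, M. Röckner, Sharp non-uniqueness in law for stochastic differential equations on the whole space, arXiv:2510.08248.

[19] N. Nadirashvili, Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators, *Ann. Scuola Norm. Sup. Pisa Cl. Sci.* 24 (1997).

[20] M. Pierre, Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure, *Nonlinear Anal.* 6 (1982).

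[21] M. Pierre, D. Schmitt, Blowup in reaction-diffusion systems with dissipation of mass, *SIAM J. Math. Anal.* 28 (1997).

[22] H. Pragarauskas, P. A. Zanzotto, On one-dimensional stochastic differential equations driven by stable processes, *Lithuanian Math. J.* 40 (2000).

[23] D. W. Stroock, S. R. S. Varadhan, *Multidimensional Diffusion Processes*, Springer, 1979.

[24] P. A. Zanzotto, On stochastic differential equations driven by a Cauchy process and other stable Lévy motions, *Ann. Probab.* 30 (2002).
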